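\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\Inn}{{\mathrm{Inn}}}
\newcommand{\Out}{{\mathrm{Out}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\FP}{{\mathrm{FP}}}
\newcommand{\tr}{{\mathrm{tr}}}

\title[Normal subgroups and $L^2$--Betti numbers]{Normal subgroups with a nonzero\\ $L^2$--Betti number are separable}
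\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a residually finite group of type $\FP_{j+1}$ whose $j$--th $L^2$--Betti number is nonzero, for some $j$. For instance, $N$ can be any residually finite fundamental group of a finite aspherical complex with nonzero Euler characteristic. It is proved that the outer automorphism group of $N$ is residually finite, and that $N$ is separable in every residually finite group which contains it as a normal subgroup. Both results have analogues for virtual residual $p$--finiteness. No conjugacy separability, negative curvature, or cohomological goodness is assumed. Two more properties of extensions with kernel $N$ are established. Profinite completion is exact on the extension if $N$ is centerless. The Dehn function of the quotient is bounded by that of the ambient group if $N$ has a finite classifying space with nonzero Euler characteristic.
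\end{abstract}

\maketitle

\section{Introduction}

Residual finiteness passes from a finitely generated group $N$ to its automorphism group $\Aut(N)$, by a theorem of Baumslag \cite{Baumslag}. Whether it passes further to the outer automorphism group $\Out(N)$ is a harder matter, because quotients rarely inherit residual finiteness. Recall that a subgroup is \emph{separable} if it is an intersection of finite-index subgroups. A normal subgroup is separable exactly when the quotient is residually finite, so the issue is the separability of $\Inn(N)$ in $\Aut(N)$.

Grossman \cite{Grossman} proved this separability for free groups and orientable surface groups, and deduced that mapping class groups are residually finite. On the other hand, finite generation alone gives no control. In Wise's version \cite{Wise} of the Rips construction \cite{Rips}, an arbitrary finitely presented group appears as the quotient of a residually finite group by a finitely generated normal subgroup. Bumagin and Wise \cite{BW} realize every finitely presented group as the outer automorphism group of a finitely generated residually finite group. It is natural to ask what happens for groups with the stronger finiteness properties that occur in topology.

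\begin{question}\label{main_question}
Let $N$ be the fundamental group of a finite aspherical complex. If $N$ is residually finite, when is $\Out(N)$ residually finite? If $N$ is normal in a residually finite group, when is it separable?
\end{question}

The residual finiteness of $\Out(N)$ has been established for several large families of groups. They include finitely generated residually finite groups with infinitely many ends \cite{MO}, one-ended groups that are hyperbolic relative to virtually polycyclic subgroups \cite{LM}, and virtually compact special groups and compact $3$--manifold groups \cite{AMS}. Recent additions are finitely presented residually free groups \cite{CK} and free-by-cyclic groups \cite{DHKT}. Virtual residual $p$--finiteness of $\Out(N)$ is known for a shorter list, see \cite{Paris,Toinet,LM}. These results rest on conjugacy separability, or on actions on hyperbolic spaces, or on both. Neither is available for a general aspherical complex. In particular, we have found no answer to Question \ref{main_question} in the literature for closed aspherical manifolds with nonzero Euler characteristic, even assuming that the fundamental group is linear.

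In this paper we answer both parts of Question \ref{main_question} for all groups that are not $L^2$--acyclic. We call a group $N$ \emph{$L^2$--essential in degree $j$} if it is of type $\FP_{j+1}$ over $\Z$ and its $L^2$--Betti number $b^{(2)}_j(N)$ is positive. We call it \emph{$L^2$--essential} if this holds in some degree $j\geq0$. Throughout, $p$ stands for a prime, and \emph{residually $p$} means residually a finite $p$--group.

\begin{theorem}\label{main_out}
Let $N$ be an $L^2$--essential group. If $N$ is residually finite, then so is $\Out(N)$. If $N$ is virtually residually $p$, then so is $\Out(N)$.
\end{theorem}

The Euler characteristic of a finite aspherical complex is the alternating sum of the $L^2$--Betti numbers of its fundamental group. This leads to a consequence in which $L^2$--invariants do not appear.

\begin{corollary}\label{main_aspherical}
Let $X$ be a connected finite aspherical complex, or a connected closed aspherical manifold, with $\chi(X)\neq0$. If $\pi_1(X)$ is residually finite, then the group of homotopy classes of self-homotopy equivalences of $X$ is residually finite. If $\pi_1(X)$ is linear in characteristic $0$, then that group is also virtually torsion-free.
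\end{corollary}

The groups in Corollary \ref{main_aspherical} need not be conjugacy separable. Indeed, they include Miller's free-by-free groups with unsolvable conjugacy problem \cite{Miller}. We obtain Theorem \ref{main_out} from the following statement about arbitrary ambient groups.

\begin{theorem}\label{main_quotient}
Let $N$ be an $L^2$--essential normal subgroup of a group $G$. If $G$ is residually finite, then so is $G/N$. If $G$ is virtually residually $p$, then so is $G/N$.
\end{theorem}

Separability concerns the closure of $N$ in the profinite topology of $G$. A companion problem is whether $G$ induces the full profinite topology on $N$. The classical sufficient condition on the kernel is that its profinite completion $\widehat{N}$ has trivial center \cite{Anderson}. For $L^2$--essential groups, it suffices to know the center of $N$ itself.

\begin{theorem}\label{main_exact}
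Let $N$ be a residually finite $L^2$--essential group with trivial center. Then every short exact sequence of groups $1\to N\to G\to Q\to 1$ induces a short exact sequence of profinite completions $1\to\widehat{N}\to\widehat{G}\to\widehat{Q}\to1$.
\end{theorem}

The Rips construction also produces quotients with unsolvable word problem from ambient groups with linear Dehn function. A nonzero Euler characteristic of the kernel rules out this behavior too, with no assumption of residual finiteness.

\begin{theorem}\label{main_Dehn}
Let $N$ be a normal subgroup of a finitely generated group $G$. Suppose that $N$ has a finite classifying space with nonzero Euler characteristic. If $G$ has solvable word problem, then so does $G/N$. If $G$ is finitely presented, then the Dehn functions of suitable finite presentations satisfy
$$\delta_{G/N}(\ell)\leq\delta_G(c\ell)+\ell$$
for some constant $c$ and all $\ell\geq1$.
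\end{theorem}

For a non-elementary word hyperbolic kernel, such an inequality follows from Mosher's quasi-isometric section \cite{Mosher}, which is built from the Gromov boundary of the kernel.

The nonvanishing hypothesis cannot be dropped from Theorems \ref{main_out} and \ref{main_quotient}. Appendix \ref{Sec-acyclic} describes an $L^2$--acyclic linear group with a finite classifying space for which both conclusions fail. That group is not the fundamental group of a closed aspherical manifold, and we leave open whether $\Out(\pi_1(X))$ is residually finite for $L^2$--acyclic closed aspherical manifolds $X$ with residually finite fundamental group. In particular, our results do not contain the known ones for $3$--manifold groups or free-by-cyclic groups.

Let us outline the proof of Theorem \ref{main_out}. The finite quotients of $\Aut(N)$ that are normally used come from the action on $N/K$, for characteristic finite-index subgroups $K$. They depend only on the action on $\widehat{N}$. The profinite completion sees the first homology of finite-index subgroups, but in general it does not see their higher homology. We therefore bring in a second supply of finite quotients, namely the congruence quotients of the action of $\Aut(N)$ on $H_j(K;\Z)$. (Accordingly, we do not claim that $\Out(N)$ injects into $\Out(\widehat{N})$.) Suppose that no quotient of these two kinds separates an automorphism $\alpha$ from $\Inn(N)$. Then for each $K$, some element $n_K\in N$ acts as $\alpha$ does on both $N/K$ and $H_j(K;\R)$. The difficulty is that $n_K$ varies with $K$.

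To control $n_K$, we compute the trace of $\alpha$ on $H_j(K;\R)$, twisted by the deck transformation $n_K^{-1}$, in two ways. On homology, it equals the Betti number of $K$, which is comparable to the index $[N:K]$ by L\"uck's approximation theorem. On chains, it equals $[N:K]$ times a fixed linear combination of matrix coefficients of the harmonic projection, translated by $n_K^{-1}$. Those coefficients are uniformly small outside a fixed finite subset of $N$. Hence $n_K$ can be chosen in a finite set independent of $K$, and $\alpha$ is inner.

Several ingredients of this argument have precedents. Traces over a group ring that locate fixed point classes go back to Reidemeister and Wecken, see \cite{Jiang}. Liu \cite{Liu} detects periodic orbit classes of surface homeomorphisms with Lefschetz numbers twisted by finite quotients, in the presence of conjugacy separability. Stallings \cite{Stallings} uses the trace of the identity map to prove Gottlieb's theorem on centers, and Nakamura \cite{Nakamura} gives a profinite version. Our proof of Theorem \ref{main_Dehn} uses Stallings' trace. Koberda \cite{Koberda} detects nontrivial surface mapping classes on the first homology of finite covers. Kionke \cite{Kionke} studies normalized traces of finite group actions on homology in towers of covers.

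Section \ref{Sec-setting} fixes notation for automorphisms acting on homology, and Section \ref{Sec-review} recalls the facts about $L^2$--Betti numbers that we use. The trace estimate, which is the main step, occupies Section \ref{Sec-trace}. Sections \ref{Sec-RF} and \ref{Sec-Rp} prove the two halves of Theorem \ref{main_quotient}. Theorems \ref{main_exact} and \ref{main_Dehn} are proved in Sections \ref{Sec-exact} and \ref{Sec-Dehn}. Section \ref{Sec-out} derives Theorem \ref{main_out} and Corollary \ref{main_aspherical}.

\section{Automorphisms and finite-index subgroups}\label{Sec-setting}

In this section, we describe on the chain level how automorphisms act on the homology of finite-index subgroups. The material is standard, see \cite[Chapters I--III and VIII]{Brown}.

A group $N$ is of \emph{type $\FP_{j+1}$} if the trivial module $\Z$ has a resolution $C_\bullet\to\Z$ by free left $\Z N$--modules with $C_q$ finitely generated for $q\leq j+1$. For $j\geq0$, such a group is finitely generated. A group is of type $\FP_{j+1}$ if and only if a given finite-index subgroup is \cite[Chapter VIII, Proposition 5.1]{Brown}.

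Let $\alpha$ be an automorphism of $N$. A \emph{lift} of $\alpha$ is an augmentation-preserving chain map $f\colon C_\bullet\to C_\bullet$ such that
$$f(xv)=\alpha(x)f(v)$$
for all $x\in N$ and $v\in C_\bullet$. Lifts exist, and any two lifts of the identity are chain homotopic over $\Z N$. A composition of lifts is a lift of the composition. For $n\in N$, we write $\iota_n$ for the inner automorphism $x\mapsto nxn^{-1}$. Multiplication by $n$ is a lift of $\iota_n$.

Let $K$ be a finite-index normal subgroup of $N$. The complex
$$C_\bullet(K)=\R[N/K]\otimes_{\Z N}C_\bullet=\R\otimes_{\Z K}C_\bullet$$
computes $H_*(K;\R)$. If $\alpha(K)=K$, then any lift of $\alpha$ descends to $C_\bullet(K)$. The resulting map $\alpha_*$ on homology is the one induced by the restriction $\alpha|_K$. The same holds with coefficients in $\Z$ or $\F_p$. We write
$$\alpha\equiv\iota_n\bmod K$$
if $\alpha$ preserves $K$ and induces the same automorphism of $N/K$ as $\iota_n$.

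\begin{convention}\label{settings}
Let $N$ be of type $\FP_{j+1}$.
\begin{enumerate}
\item We fix a resolution $C_\bullet$ as above, with a $\Z N$--basis in each degree. The basis of $C_j$ is denoted by $e_1,\dots,e_r$. We give $C_j(K)$ the inner product for which the vectors $xe_k$, with $x\in N/K$ and $1\leq k\leq r$, are orthonormal, and we do likewise in the other degrees.
\item We denote by $L(K)$ the quotient of $H_j(K;\Z)$ by its torsion subgroup. It is a free abelian group of finite rank $b_j(K)$, and $H_j(K;\R)=\R\otimes L(K)$.
\item A \emph{residual chain} in $N$ is a sequence $K_1\supset K_2\supset\cdots$ of finite-index normal subgroups with trivial intersection.
\end{enumerate}
\end{convention}

If $N$ and $K$ are both normal in a larger group $G$, then conjugation defines a homomorphism $G\to\GL(L(K))$. Its kernel contains $K$, since inner automorphisms act trivially on homology. Thus $N$ has finite image in $\GL(L(K))$.

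\section{Review on $L^2$--Betti numbers}\label{Sec-review}

In this section, we recall the definition of $L^2$--Betti numbers and state the results about them that are needed later. Our reference is L\"uck's book \cite{Lueck_book}.

Let $N$ be of type $\FP_{j+1}$. The adjoint of a matrix over $\Z N$ is obtained by transposing it and inverting all group elements. The \emph{combinatorial Laplacian} in degree $j$ is the $\Z N$--linear endomorphism
$$\Delta=\partial_j^*\partial_j+\partial_{j+1}\partial_{j+1}^*$$
of $C_j$. It extends to a positive semidefinite operator on $\ell^2(N)^r$, also denoted by $\Delta$. For each finite-index normal subgroup $K$, it induces the usual Laplacian $\Delta_K$ on $C_j(K)$. The norms of all these operators are bounded by the sum of the absolute values of the coefficients in the matrix of $\Delta$.

Denote by $P$ and $P_K$ the orthogonal projections onto the kernels of $\Delta$ in $\ell^2(N)^r$ and of $\Delta_K$ in $C_j(K)$. They commute with the left action of $N$. The \emph{$j$--th $L^2$--Betti number} of $N$ is
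\begin{equation}\label{b2_def}
b^{(2)}_j(N)=\sum_{k=1}^r\langle Pe_k,e_k\rangle=\sum_{k=1}^r\|Pe_k\|^2.
\end{equation}
It does not depend on the resolution. The kernel of $\Delta_K$ is the orthogonal complement of the boundaries inside the cycles, so it has dimension $b_j(K)$. Computing the trace of $P_K$ in the orthonormal basis gives
\begin{equation}\label{bK_def}
\frac{b_j(K)}{[N:K]}=\sum_{k=1}^r\|P_Ke_k\|^2.
\end{equation}

\begin{theorem}[{L\"uck \cite{Lueck_approx}; see also \cite[Chapter 13]{Lueck_book}}]\label{approximation}
If $N$ is of type $\FP_{j+1}$, then every residual chain $(K_i)$ in $N$ satisfies
$$\lim_{i\to\infty}\frac{b_j(K_i)}{[N:K_i]}=b_j^{(2)}(N).$$
\end{theorem}

L\"uck proves the convergence of normalized kernel dimensions for every finite matrix over $\Z N$. Theorem \ref{approximation} is the case of the matrix of $\Delta$.

\begin{proposition}[{\cite[Theorems 1.35, 6.54, and 7.2]{Lueck_book}}]\label{L2_facts}\
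\begin{enumerate}
\item If $N$ has a finite classifying space $X$, then $\chi(X)=\sum_j(-1)^jb_j^{(2)}(N)$.
\item If $N'$ has finite index in $N$, then $b_j^{(2)}(N')=[N:N']\cdot b_j^{(2)}(N)$.
\item \textup{(Cheeger--Gromov \cite{CG})} If $N$ has an infinite amenable normal subgroup, then all its $L^2$--Betti numbers vanish.
\end{enumerate}
\end{proposition}

In particular, a group is $L^2$--essential in degree $j$ if and only if a given finite-index subgroup is.

\section{Twisted traces of automorphisms}\label{Sec-trace}

In this section, we show that the traces of an automorphism, twisted by deck transformations, are concentrated on a finite set of group elements which does not depend on the cover.

\begin{theorem}\label{trace_estimate}
Let $N$ be a group of type $\FP_{j+1}$, let $\alpha\in\Aut(N)$, and let $\epsilon>0$. Then there is a finite subset $S$ of $N$ with the following property.

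For any residual chain $(K_i)$ in $N$, and for all sufficiently large $i$, every $n\in N\setminus SK_i$ with $\alpha\equiv\iota_n\bmod K_i$ satisfies
$$\left|\tr\left((\iota_n^{-1}\alpha)_*\colon H_j(K_i;\R)\to H_j(K_i;\R)\right)\right|\leq\epsilon\cdot[N:K_i].$$
\end{theorem}

We prove this using two lemmas. The first is a trace formula, and the second bounds its terms. Fix a lift $f$ of $\alpha$, and write
\begin{equation}\label{lift_matrix}
f(e_k)=\sum_{l=1}^r\sum_{h\in H}a_{kl}(h)\,he_l,
\end{equation}
where $H$ is a finite subset of $N$ and the $a_{kl}(h)$ are integers.

\begin{lemma}\label{trace_formula}
Let $K$ be a finite-index normal subgroup of $N$, and suppose $\alpha\equiv\iota_n\bmod K$. Then the trace of $(\iota_n^{-1}\alpha)_*$ on $H_j(K;\R)$ equals
$$[N:K]\cdot\sum_{k,l=1}^r\sum_{h\in H}a_{kl}(h)\,\left\langle n^{-1}he_l,\,P_Ke_k\right\rangle.$$
\end{lemma}

\begin{proof}
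The map $v\mapsto n^{-1}f(v)$ is a lift of $\iota_n^{-1}\alpha$. Let $u$ be the endomorphism that it induces on $C_j(K)$. For $v\in\ker\Delta_K$, the chain $uv$ is a cycle, and $P_Kuv$ is the representative of its homology class in $\ker\Delta_K$. So the trace on homology equals $\tr(P_KuP_K)=\tr(P_Ku)$.

By assumption, $n^{-1}\alpha(x)=xn^{-1}$ holds in $N/K$ for every $x\in N/K$. Hence
$$u(xe_k)=\sum_{l,h}a_{kl}(h)\,xn^{-1}he_l.$$
Since $P_K$ is self-adjoint and commutes with the orthogonal action of $x$, we get
$$\langle P_Ku(xe_k),xe_k\rangle=\langle u(xe_k),xP_Ke_k\rangle=\sum_{l,h}a_{kl}(h)\,\langle n^{-1}he_l,P_Ke_k\rangle.$$
The last expression does not involve $x$. Summing over $x\in N/K$ and over $k$ proves the lemma.
\end{proof}

\begin{lemma}\label{concentration}
For every $\eta>0$, there is a finite subset $B$ of $N$ with the following property. For any residual chain $(K_i)$ in $N$, and for all sufficiently large $i$, the inequality
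$$\left|\langle xe_l,P_{K_i}e_k\rangle\right|<\eta$$
holds for all $x\in N\setminus BK_i$ and all $k,l$.
\end{lemma}

\begin{proof}
Put $b=b_j^{(2)}(N)$, and let $\lambda>0$ be a common upper bound for the norms of $\Delta$ and all the $\Delta_K$. By the spectral theorem, $(1-\Delta/\lambda)^m$ converges strongly to $P$ as $m\to\infty$. By (\ref{b2_def}), we can fix $m$ so that $T=(1-\Delta/\lambda)^m$ satisfies
\begin{equation}\label{T_bound}
\sum_k\|Te_k\|^2<b+\eta^2/2.
\end{equation}
As $T$ is a polynomial in $\Delta$, there is a finite subset $B$ of $N$ such that every $Te_k$ is a linear combination of vectors $xe_l$ with $x\in B$.

Let $K=K_i$, with $i$ large enough that $B$ injects into $N/K$ and that
\begin{equation}\label{K_bound}
\frac{b_j(K)}{[N:K]}>b-\eta^2/2.
\end{equation}
The latter is possible by Theorem \ref{approximation}. Put $T_K=(1-\Delta_K/\lambda)^m$. The vector $T_Ke_k$ is the image of $Te_k$ in $C_j(K)$. It has the same norm as $Te_k$, because $B$ injects.

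From $P_K\Delta_K=0$ we get $P_KT_K=P_K$. Thus $P_Ke_k$ is the orthogonal projection of $T_Ke_k$ to $\ker\Delta_K$. The Pythagorean theorem, together with (\ref{bK_def}), (\ref{T_bound}), and (\ref{K_bound}), gives
$$\sum_k\|T_Ke_k-P_Ke_k\|^2=\sum_k\|Te_k\|^2-\frac{b_j(K)}{[N:K]}<\eta^2.$$
If $x\notin BK$, then the unit vector $xe_l$ is orthogonal to $T_Ke_k$. Therefore
$$|\langle xe_l,P_Ke_k\rangle|=|\langle xe_l,P_Ke_k-T_Ke_k\rangle|<\eta.\qedhere$$
\end{proof}

We now deduce Theorem \ref{trace_estimate}. Choose $\eta>0$ with $\eta\cdot\sum_{k,l,h}|a_{kl}(h)|\leq\epsilon$. Take $B$ from Lemma \ref{concentration}, and set
$$S=\{hx^{-1}\colon h\in H,\ x\in B\}.$$
If $n\notin SK_i$, then $n^{-1}h\notin BK_i$ for every $h\in H$, since $K_i$ is normal. So for large $i$, independently of $n$, every inner product in Lemma \ref{trace_formula} has absolute value less than $\eta$. The trace is then at most $\epsilon\cdot[N:K_i]$ in absolute value, and Theorem \ref{trace_estimate} is proved.

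We apply the theorem in the following form.

\begin{corollary}\label{finite_candidates}
Let $N$ be $L^2$--essential in degree $j$, and let $\alpha\in\Aut(N)$. Then there is a finite subset $S$ of $N$ with the following property. For any residual chain $(K_i)$ in $N$, and for all sufficiently large $i$, if $n\in N$ satisfies $\alpha\equiv\iota_n\bmod K_i$, and if $\alpha$ and $\iota_n$ act identically on $L(K_i)$, then $n\in SK_i$.
\end{corollary}

\begin{proof}
Take $S$ from Theorem \ref{trace_estimate} with $\epsilon=b_j^{(2)}(N)/2$. For $n$ as in the statement, the trace in that theorem equals $b_j(K_i)$. By Theorem \ref{approximation}, this exceeds $\epsilon\cdot[N:K_i]$ for large $i$.
\end{proof}

\section{Residual finiteness of quotients}\label{Sec-RF}

In this section, we prove the first half of Theorem \ref{main_quotient}. The ambient group is not required to be finitely generated.

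\begin{theorem}\label{quotient_RF}
If $N$ is an $L^2$--essential normal subgroup of a residually finite group $G$, then $G/N$ is residually finite.
\end{theorem}

Suppose that $N$ is $L^2$--essential in degree $j$. For any finite-index normal subgroup $U$ of $G$, the intersection $N\cap U$ is normal in $G$ and has finite index in $N$. The quotient map and the conjugation action together define a homomorphism
\begin{equation}\label{rho_def}
\rho_U\colon G\to G/U\times\GL(L(N\cap U)).
\end{equation}
Its kernel contains $N\cap U$, so $\rho_U(N)$ is finite.

\begin{lemma}\label{detection}
Let $g\in G\setminus N$. Let $U_1\supset U_2\supset\cdots$ be finite-index normal subgroups of $G$ whose intersection meets $\langle N,g\rangle$ trivially. Then $\rho_{U_i}(g)\notin\rho_{U_i}(N)$ for all sufficiently large $i$.
\end{lemma}

\begin{proof}
The subgroups $K_i=N\cap U_i$ form a residual chain in $N$. Let $\alpha\in\Aut(N)$ be the conjugation by $g$, and take $S$ from Corollary \ref{finite_candidates}.

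Assume to the contrary that, for infinitely many $i$, there is $n_i\in N$ with $\rho_{U_i}(g)=\rho_{U_i}(n_i)$. The first coordinate says that $gU_i=n_iU_i$. Since $N/K_i$ embeds in $G/U_i$, this implies $\alpha\equiv\iota_{n_i}\bmod K_i$. The second coordinate says that $\alpha$ and $\iota_{n_i}$ act identically on $L(K_i)$. Corollary \ref{finite_candidates} then gives $n_i\in SK_i$, and hence $g\in SU_i$, for infinitely many $i$.

As $S$ is finite, a single $s\in S$ satisfies $s^{-1}g\in U_i$ for infinitely many $i$, and therefore for all $i$. The element $s^{-1}g$ lies in $\langle N,g\rangle$, so it is trivial. This contradicts $g\notin N$.
\end{proof}

To finish the proof of Theorem \ref{quotient_RF}, let $g\in G\setminus N$. The group $\langle N,g\rangle$ is countable. For each of its nontrivial elements, choose a finite-index normal subgroup of $G$ that misses it, and take successive intersections. This yields a sequence $(U_i)$ as in Lemma \ref{detection}. Hence $\rho_U(g)\notin\rho_U(N)$ for some $U=U_i$.

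The group $\rho_U(G)$ is residually finite, because the target in (\ref{rho_def}) is. So there is a homomorphism $\psi$ from $\rho_U(G)$ onto a finite group which is injective on the finite set $\rho_U(N)\cup\{\rho_U(g)\}$. Then $\psi\rho_U(G)/\psi\rho_U(N)$ is a finite quotient of $G/N$ in which $g$ has nontrivial image. Theorem \ref{quotient_RF} follows.

\section{Residual $p$--finiteness of quotients}\label{Sec-Rp}

In this section, we prove the second half of Theorem \ref{main_quotient}, in a more precise form.

\begin{theorem}\label{quotient_Rp}
Let $N$ be a normal subgroup of a group $G$, and suppose that $N$ is $L^2$--essential in degree $j$.
\begin{enumerate}
\item If $G$ is residually $p$ and acts trivially on $H_j(N;\F_p)$, then $G/N$ is residually $p$.
\item If $G$ is virtually residually $p$, then $G/N$ is virtually residually $p$.
\end{enumerate}
\end{theorem}

The one new point is that the homological representations stay within the class of residually $p$ groups.

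\begin{lemma}\label{unipotent}
Suppose that $G$ acts trivially on $H_j(N;\F_p)$, and that $U$ is a normal subgroup of $p$--power index in $G$. Then $\rho_U(G)$ is residually $p$.
\end{lemma}

\begin{proof}
Put $K=N\cap U$, so that $N/K$ is a finite $p$--group. Let $z\in U$, let $\alpha\in\Aut(N)$ be the conjugation by $z$, and let $f$ be a lift of $\alpha$. The automorphism $\alpha$ is the identity on $N/K$. So for every finite-dimensional right $\F_p[N/K]$--module $V$, the formula $w\otimes v\mapsto w\otimes f(v)$ defines a chain map of $V\otimes_{\Z N}C_\bullet$. It induces an endomorphism $z_V$ of $H_j(N;V)$, naturally in $V$.

We claim that $z_V$ is unipotent. For the trivial module $V=\F_p$, it is the identity by hypothesis. For a short exact sequence $0\to V'\to V\to V''\to0$, the sequence
$$H_j(N;V')\to H_j(N;V)\to H_j(N;V'')$$
is exact, so $z_V$ is unipotent whenever $z_{V'}$ and $z_{V''}$ are. All composition factors of $V$ are trivial, because $N/K$ is a $p$--group. The claim follows by induction on $\dim V$.

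Taking $V=\F_p[N/K]$, we find that every element of $U$ acts unipotently on the finite vector space $H_j(K;\F_p)$, and hence with $p$--power order. Since $G/U$ is a $p$--group, $G$ acts on $H_j(K;\F_p)$ through a $p$--group. The module $L(K)/pL(K)$ is a quotient of $H_j(K;\Z)\otimes\F_p$, which embeds naturally in $H_j(K;\F_p)$. So $G$ also acts on $L(K)/pL(K)$ through a $p$--group.

For each $m\geq1$, the kernel of $\GL(L(K)/p^mL(K))\to\GL(L(K)/pL(K))$ is a $p$--group. Therefore the image of $G$ in $G/U\times\GL(L(K)/p^mL(K))$ is a finite $p$--group. As $m$ varies, these quotients separate the elements of $\rho_U(G)$.
\end{proof}

For statement (1) of Theorem \ref{quotient_Rp}, let $g\in G\setminus N$. Since $G$ is residually $p$, the subgroups $U_i$ in Lemma \ref{detection} can be chosen of $p$--power index. So $\rho_U(g)\notin\rho_U(N)$ for some normal subgroup $U$ of $p$--power index. By Lemma \ref{unipotent}, there is a homomorphism $\psi$ from $\rho_U(G)$ onto a finite $p$--group which is injective on $\rho_U(N)\cup\{\rho_U(g)\}$. Then $g$ has nontrivial image in the $p$--group $\psi\rho_U(G)/\psi\rho_U(N)$, which is a quotient of $G/N$.

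For statement (2), let $G'$ be a residually $p$ subgroup of finite index in $G$. The group $N'=N\cap G'$ is normal in $G'$. It has finite index in $N$, so it is $L^2$--essential in degree $j$. Let $G''$ be the kernel of the action of $G'$ on the finite group $H_j(N';\F_p)$. It has finite index in $G'$ and contains $N'$. By statement (1), $G''/N'$ is residually $p$. Since $G''\cap N=N'$, this group embeds in $G/N$ with finite index. Theorem \ref{quotient_Rp} is proved, and with it Theorem \ref{main_quotient}.

\section{Profinite completions of extensions}\label{Sec-exact}

In this section, we prove Theorem \ref{main_exact}. Profinite completion is right exact, and $\widehat{N}\to\widehat{G}$ is injective if and only if $G$ induces the full profinite topology on $N$ \cite[Proposition 3.2.5 and Lemma 3.2.6]{RZ}. So it is enough to prove the following statement.

\begin{theorem}\label{full_topology}
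Let $N$ be a normal subgroup of a group $G$. Suppose that $N$ is residually finite and $L^2$--essential, with trivial center. Then every finite-index subgroup of $N$ contains $N\cap U$ for some finite-index normal subgroup $U$ of $G$.
\end{theorem}

\begin{proof}
Let $N$ be $L^2$--essential in degree $j$. Let $K_i$ be the intersection of all subgroups of $N$ of index at most $i$. Since $N$ is finitely generated and residually finite, $(K_i)$ is a residual chain of characteristic subgroups. Every finite-index subgroup of $N$ contains $K_i$ for all large $i$. Let $U_i$ be the kernel of the conjugation action
$$G\to\Aut(N/K_i)\times\GL\left(L(K_i)/3L(K_i)\right).$$
It has finite index in $G$. We show that $N\cap U_i\subset K_i$ for all large $i$.

Take $S$ from Corollary \ref{finite_candidates} for $\alpha=\mathrm{id}$. Each nontrivial element of $S$ fails to commute with some element of $N$. Hence, for large $i$, no nontrivial element of $S$ has central image in $N/K_i$.

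Let $n\in N\cap U_i$. Then $n$ has central image in $N/K_i$, which means $\mathrm{id}\equiv\iota_n\bmod K_i$. The action of $n$ on $L(K_i)$ has finite order and is trivial modulo $3$, so it is trivial by Minkowski's lemma. For large $i$, Corollary \ref{finite_candidates} gives $n\in sK_i$ for some $s\in S$. This $s$ has central image in $N/K_i$, so $s=1$ and $n\in K_i$.
\end{proof}

\section{Dehn functions of quotients}\label{Sec-Dehn}

In this section, we prove Theorem \ref{main_Dehn}. When the Euler characteristic is nonzero, the alternating sum of traces can be computed on chains with no harmonic projection. This gives an exact counterpart of Corollary \ref{finite_candidates}, which says that loops in the quotient lift to loops of comparable length.

\begin{theorem}\label{closed_lifts}
Let $N$ be a normal subgroup of a group $G$, and let $Y$ be a finite subset of $G$. Suppose that $N$ has a finite classifying space $X$ with $\chi(X)\neq0$. Then there is a finite subset $D$ of $N$ with the following property.

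For any $\ell\geq1$ and $y_1,\dots,y_\ell\in Y$, the product $y_1\cdots y_\ell$ lies in $N$ if and only if there are $d_1,\dots,d_\ell\in D$ with
$$d_1y_1\,d_2y_2\cdots d_\ell y_\ell=1.$$
\end{theorem}

Take $C_\bullet$ to be the cellular chain complex of the universal cover of $X$, with a basis consisting of one lift of each cell. For a $\Z N$--linear endomorphism $u$ of $C_q$, let $\tau(u)\in\Z$ be the sum, over the basis elements $e$, of the coefficient of $1\cdot e$ in $u(e)$. For a $\Z N$--linear chain map $u$ of $C_\bullet$, put
$$\Lambda(u)=\sum_q(-1)^q\tau(u_q).$$

\begin{lemma}[{compare \cite{Stallings}}]\label{Stallings_trace}
If $u$ is a lift of the identity of $N$, then $\Lambda(u)=\chi(X)$.
\end{lemma}

\begin{proof}
For $\xi,\zeta\in\Z N$, the products $\xi\zeta$ and $\zeta\xi$ have the same coefficient of $1$. Hence $\tau(vw)=\tau(wv)$ for $\Z N$--linear maps $v\colon C_q\to C_{q'}$ and $w\colon C_{q'}\to C_q$. It follows that $\Lambda(\partial w+w\partial)=0$ for every $\Z N$--linear map $w$ of degree one. As $u$ is chain homotopic to the identity, $\Lambda(u)=\Lambda(\mathrm{id})=\chi(X)$.
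\end{proof}

For each $y\in Y$, choose a lift $f_y$ of the automorphism $x\mapsto yxy^{-1}$ of $N$. Let $H$ be a finite subset of $N$ such that, for all $y\in Y$ and all basis elements $e$ in all degrees, $f_y(e)$ is an integer combination of terms $he'$ with $h\in H$ and $e'$ a basis element.

\begin{lemma}\label{composite_terms}
For $y_1,\dots,y_\ell\in Y$ and any basis element $e$, the chain $f_{y_1}\cdots f_{y_\ell}(e)$ is an integer combination of terms $xe'$, where $e'$ is a basis element and $x\in N$ satisfies
$$(y_1\cdots y_\ell)^{-1}x=(y_\ell^{-1}h_\ell)\cdots(y_1^{-1}h_1)$$
for some $h_1,\dots,h_\ell\in H$.
\end{lemma}

\begin{proof}
For $\ell=1$ this is the definition of $H$. For $\ell>1$, let $x'e''$ be one of the terms of $f_{y_2}\cdots f_{y_\ell}(e)$ given by induction. Its image under $f_{y_1}$ is a combination of terms $xe'$ with $x=y_1x'y_1^{-1}h_1$ and $h_1\in H$. Then
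$$(y_1\cdots y_\ell)^{-1}x=\left((y_2\cdots y_\ell)^{-1}x'\right)\cdot(y_1^{-1}h_1),$$
which has the required form.
\end{proof}

To prove Theorem \ref{closed_lifts}, set $D=H^{-1}$. The `if' direction follows by projecting to $G/N$. Conversely, suppose that $n=y_1\cdots y_\ell$ lies in $N$. Then $f_{y_1}\cdots f_{y_\ell}$ is a lift of $\iota_n$, so
$$u(v)=n^{-1}f_{y_1}\cdots f_{y_\ell}(v)$$
defines a lift of the identity. By Lemma \ref{Stallings_trace}, $\Lambda(u)\neq0$. Hence, for some basis element $e$, the term $1\cdot e$ occurs in $u(e)$ with nonzero coefficient. In other words, $ne$ occurs in $f_{y_1}\cdots f_{y_\ell}(e)$. Lemma \ref{composite_terms}, with $x=n$, gives
$$(y_\ell^{-1}h_\ell)\cdots(y_1^{-1}h_1)=1.$$
Inverting this equation and putting $d_k=h_k^{-1}$ proves Theorem \ref{closed_lifts}.

We now derive Theorem \ref{main_Dehn}. Let $A$ be a finite generating set of $G$, and apply Theorem \ref{closed_lifts} with $Y=A\cup A^{-1}$. Represent each $d\in D$ by a word $w_d$ over $Y$, and let $c-1$ bound the lengths of these words. A word of length $\ell$ represents the identity of $G/N$ if and only if one of $|D|^\ell$ explicit words of length at most $c\ell$ represents the identity of $G$. This proves the assertion about the word problem.

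Suppose that $G=\langle A\mid R\rangle$ is a finite presentation, and let $R'=R\cup\{w_d\colon d\in D\}$. All words of $R'$ are trivial in $G/N$. If a word of length $\ell$ is trivial in $G/N$, then $\ell$ insertions of relators $w_d$ turn it into a word of length at most $c\ell$ that is trivial in $G$. The latter has area at most $\delta_G(c\ell)$ with respect to $R$. So $\langle A\mid R'\rangle$ is a presentation of $G/N$, and its Dehn function is at most $\delta_G(c\ell)+\ell$. This establishes Theorem \ref{main_Dehn}.

\begin{remark}
The inequality can fail when the Euler characteristic is zero. Young \cite{Young} constructs finitely generated torsion-free nilpotent groups $G$ of arbitrarily large class $m$ with quadratic Dehn function. Let $N$ be the last nontrivial term of the lower central series, a central free abelian subgroup. Iterated commutators of length $O(\ell)$ represent elements of size comparable to $\ell^m$ in $N$. Since $N$ is central, these words have area at least a constant times $\ell^m$ in $G/N$.
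\end{remark}

\section{Outer automorphism groups}\label{Sec-out}

In this section, we prove Theorem \ref{main_out} and Corollary \ref{main_aspherical}. We need to check that Theorem \ref{main_quotient} applies to the normal subgroup $\Inn(N)$ of $\Aut(N)$. The first lemma is known, and we include its short proof.

\begin{lemma}[{Baumslag \cite{Baumslag}, Lubotzky \cite{Lubotzky}}]\label{aut_residual}
Let $N$ be a finitely generated group. If $N$ is residually finite, then so is $\Aut(N)$. If $N$ is virtually residually $p$, then so is $\Aut(N)$.
\end{lemma}

\begin{proof}
A finitely generated residually finite group has a residual chain $(K_i)$ of characteristic subgroups, and the finite groups $\Aut(N/K_i)$ then separate the elements of $\Aut(N)$.

If $N$ is virtually residually $p$, choose $K_1$ to be a characteristic residually $p$ subgroup of finite index, and put $K_{i+1}=[K_i,K_i]K_i^p$. This is again a residual chain of characteristic subgroups. Let $W$ be the kernel of $\Aut(N)\to\Aut(N/K_2)$, which has finite index. It suffices to show that the image of $W$ in $\Aut(N/K_i)$ is a $p$--group for each $i\geq2$.

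Let $\beta$ be an element of this image whose order $m$ is prime to $p$. It acts trivially on the Frattini quotient $K_1/K_2$ of the $p$--group $K_1/K_i$. By Burnside's theorem, it acts trivially on $K_1/K_i$. For $x\in N/K_i$, write $\beta(x)=xz$ with $z\in K_1/K_i$. Then $x=\beta^m(x)=xz^m$, so $z=1$. Hence $\beta$ is the identity.
\end{proof}

\begin{lemma}\label{inn_essential}
If $N$ is residually finite and $L^2$--essential, then $\Inn(N)$ is $L^2$--essential.
\end{lemma}

\begin{proof}
The center of $N$ is finite, by Proposition \ref{L2_facts} (3). By residual finiteness, some finite-index subgroup $N'$ of $N$ meets the center trivially. The group $N'$ is $L^2$--essential, and it embeds in $\Inn(N)$ with finite index.
\end{proof}

Theorem \ref{main_out} now follows from Lemmas \ref{aut_residual} and \ref{inn_essential} and Theorem \ref{main_quotient}.

For Corollary \ref{main_aspherical}, put $N=\pi_1(X)$. A closed manifold has the homotopy type of a finite complex, so $N$ has a finite classifying space in both cases. By Proposition \ref{L2_facts} (1), $N$ is $L^2$--essential. Since $X$ is aspherical, its group of homotopy classes of self-homotopy equivalences is $\Out(N)$. The first assertion follows from Theorem \ref{main_out}.

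If $N$ is linear in characteristic $0$, then it is virtually residually $p$ for all but finitely many primes $p$, by Platonov's theorem on finitely generated linear groups \cite{Platonov}. Apply Theorem \ref{main_out} to two such primes $p\neq p'$. We obtain a finite-index subgroup of $\Out(N)$ which is both residually $p$ and residually $p'$. Such a group is torsion-free, and the corollary is proved.

\appendix

\section{$L^2$--essential versus $L^2$--acyclic}\label{Sec-acyclic}

In this appendix, we show that a finite classifying space alone is not enough in Theorems \ref{main_out} and \ref{main_quotient}. The example is elementary, and examples of its kind are probably known to experts.

For $s\in\Z[1/2]$, put
$$t_s=\left[\begin{array}{cc}1&s\\0&1\end{array}\right].$$
Let $G$ be the group of affine transformations $v\mapsto2^mt_sv+w$ of $\Z[1/2]^2$, where $m\in\Z$, $s\in\Z[1/2]$, and $w\in\Z[1/2]^2$. Let $N$ be the subgroup defined by $s\in\Z$. The parameter $s$ is a homomorphism from $G$ onto $\Z[1/2]$. So $N$ is normal, and
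$$G/N\cong\Z[1/2]/\Z.$$
This is a nontrivial divisible group, so it is not residually finite. However, $G$ embeds in $\GL(3,\Z[1/2])$, so $G$ and $N$ are linear and residually finite.

The transformations with $m=0$, $s\in\Z$, and $w\in\Z^2$ form an integral Heisenberg group. Conjugation by $v\mapsto2v$ maps this group injectively into itself, and $N$ is the resulting ascending HNN extension. So the mapping torus of a self-covering of the Heisenberg nilmanifold is a finite classifying space for $N$. As $N$ is infinite and solvable, all its $L^2$--Betti numbers vanish.

Finally, the centralizer of $N$ in $G$ is trivial. Indeed, an element that commutes with all translations is a translation, and the only translation that commutes with $v\mapsto2v$ is the identity. Hence conjugation embeds $G$ in $\Aut(N)$ and maps $N$ onto $\Inn(N)$. Therefore $\Out(N)$ contains $\Z[1/2]/\Z$, and it is not residually finite.

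\end{document}
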